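\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,enumerate,mathrsfs}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\dot W^{1,p}}
\newcommand{\e}{\mathfrak e}
\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\B}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Sharp stability in the presence of bubbling]{Sharp stability for critical points of the Sobolev inequality near nonlinear superpositions of bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

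\begin{document}

\begin{abstract}
Let $1<p<n$ and let $u$ be close to a sum of any number of weakly interacting Talenti bubbles. We prove that
\[
\|Du-D\sigma\|_{L^p(\R^n)}^{\max\{1,p-1\}}+Q\le C\,\|\Delta_pu+|u|^{p^*-2}u\|_{W^{-1,q}(\R^n)},
\]
where $Q$ is the interaction of a suitable family of bubbles and $\sigma$ is obtained from their maximum by solving a fixed number $k$ of $p$-Poisson equations. Thus the sharp one-bubble inequality of Liu and Zhang \cite{LZ} survives bubbling, with the same exponent and in every dimension. For $p\le2$ we find the optimal modulus of continuity for each $k\ge1$; it is linear exactly when $n<p+kp^2/(p-1)$. The estimates of Figalli--Glaudo and Deng--Sun--Wei for $p=2$ follow as special cases.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Throughout the paper $n\ge2$, $1<p<n$, $p^*=\frac{np}{n-p}$ and $q=\frac p{p-1}$. We write $\W$ for the space of functions in $L^{p^*}(\R^n)$ with gradient in $L^p(\R^n)$, and $W^{-1,q}$ for its dual. Let $S$ be the best constant in the Sobolev inequality
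\begin{equation}\label{sob}
S\|u\|_{p^*}\le\|Du\|_p .
\end{equation}
After normalization, the critical points of \eqref{sob} are the nontrivial zeros of
\[
P(u):=-\Delta_pu-|u|^{p^*-2}u,\qquad \Delta_pu=\dv(|Du|^{p-2}Du).
\]
We call $\Gamma(u):=\|P(u)\|_{W^{-1,q}}$ the \emph{residual} of $u$. By \cite{Sc,Ve}, the positive zeros of $P$ in $\W$ are the \emph{Talenti bubbles}
\[
U[z,\ell](x)=\ell^{-\frac{n-p}p}U\Big(\frac{x-z}\ell\Big),\qquad U(x)=a_{n,p}\,(1+|x|^q)^{-\frac{n-p}p},\qquad z\in\R^n,\ \ell>0 .
\]
Each of them has energy $\|DU\|_p^p=S^n$. We measure the \emph{interaction} of a family $U_i=U[z_i,\ell_i]$, $1\le i\le\nu$, by
\[
Q=Q(U_1,\dots,U_\nu):=\max_{i\ne j}Q_{ij},\qquad Q_{ij}=Q_{ji}:=\ell_i^{\frac{n-p}p}U_j(z_i)\quad\text{if }\ell_i\le\ell_j,
\]
with $Q=0$ if $\nu=1$. Note that $Q_{ij}\to0$ if and only if $\frac{\ell_i}{\ell_j}+\frac{\ell_j}{\ell_i}+\frac{|z_i-z_j|^2}{\ell_i\ell_j}\to\infty$.

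\subsection{Stability of minimizers}
The extremals of \eqref{sob} are the multiples of bubbles \cite{Au,Ta}. For $p=2$, Bianchi and Egnell \cite{BE} showed that the deficit in \eqref{sob} bounds the squared gradient distance to the extremals. For general $p$, the contributions \cite{CFMP,FN} were followed by the theorem of Figalli and Zhang \cite{FZ}, in which the distance appears with the optimal power $\max\{2,p\}$. The dependence of its constant on the dimension was recently determined by Zhou and Zou \cite{ZZ}.

\subsection{Stability of critical points}
A function with small residual may contain several bubbles. The following description is due to Struwe \cite{St} for $p=2$ and to Mercuri and Willem \cite{MW} for general $p$. We quote it in the form proved by Antonini, Ciraolo and Gatti \cite{ACG}, which includes the vanishing of the interaction.

\begin{theorem}\label{struwe}
Let $\nu\ge1$ and let $u_m\in\W$ be nonnegative functions with $\Gamma(u_m)\to0$ and
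\begin{equation}\label{window}
(\nu-\tfrac12)S^n\le\|Du_m\|_p^p\le(\nu+\tfrac12)S^n .
\end{equation}
Then, along a subsequence, there are bubbles $U_{1,m},\dots,U_{\nu,m}$ whose interaction tends to zero and such that $\|Du_m-\sum_iDU_{i,m}\|_p\to0$.
\end{theorem}

For $p=2$ the rate in this theorem is known. Ciraolo, Figalli and Maggi \cite{CFM} proved that it is linear in $\Gamma$ when $\nu=1$. Figalli and Glaudo \cite{FG} extended this to all $\nu$ when $n\le5$, and disproved it when $n\ge6$. Deng, Sun and Wei \cite{DSW} then found the optimal rates $\Gamma|\log\Gamma|^{1/2}$ for $n=6$ and $\Gamma^{\frac{n+2}{2(n-2)}}$ for $n\ge7$.

For general $p$, Liu and Zhang \cite{LZ} proved that if $u$ is close to a single bubble, then
\begin{equation}\label{LZ}
\|Du-DU[z,\ell]\|_p^{\max\{1,p-1\}}\le C\,\Gamma(u)
\end{equation}
for some $z$ and $\ell$, and the exponent is optimal. An estimate with a non-optimal exponent was obtained independently by Ciraolo and Gatti \cite{CG}. There are now anisotropic, affine and trace counterparts \cite{ACG,FLY,YZ}. The question whether bubbling can be allowed for $p\ne2$ is the second open problem in \cite{ACG}. To extend \eqref{LZ} to several bubbles one has to deal with three obstacles.

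\noindent\textbf{Failure of superposition:} The tails of bubbles are almost $p$-harmonic, but their sum is not. As a result, \eqref{LZ} is false for sums of bubbles whenever $p\ne2$; see Theorem \ref{sharp}(3). By \cite{FG} it is also false for $p=2$ and $n\ge6$. So the bubbles have to be combined in another way.

\noindent\textbf{Size of the interaction:} For $p=2$ one bounds $Q$ by testing the equation with the dilation mode of a bubble. For $p\ne2$ the nonlinearity of $\Delta_p$ produces an error of the same order as $Q$ itself.

\noindent\textbf{Degeneracy between the bubbles:} A function with several peaks has saddle points. For $p>2$ the linearized operator degenerates there, and we have no description of the set on which this happens.

We combine the bubbles as follows. For $0\le v\in L^{p^*}$ let $Tv\in\W$ be the unique solution of
\[
-\Delta_p(Tv)=v^{p^*-1}.
\]
Fix $r\in[\max\{1,p-1\},\infty]$ and define the \emph{superpositions} of $U_1,\dots,U_\nu$ by
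\begin{equation}\label{sigma}
\sigma_0:=\Big(\sum_{i=1}^\nu U_i^r\Big)^{1/r},\qquad \sigma_k:=T^k\sigma_0 .
\end{equation}
The simplest choice is $r=\infty$, that is, $\sigma_0=\max_iU_i$. If $\nu=1$, then $\sigma_k=U_1$ for all $k$. If $p=2$ and $r=2^*-1$, then $\sigma_1=\sum_iU_i$.

\begin{theorem}\label{main}
Let $1<p<n$, $\nu\ge1$ and $k\ge n^2$. There are $\delta,C>0$, depending only on $n,p,\nu,r,k$, with the following property. If $u\in\W$ and some bubbles $\tilde U_1,\dots,\tilde U_\nu$ satisfy
\begin{equation}\label{near}
\Big\|Du-\sum_{i=1}^\nu D\tilde U_i\Big\|_p+Q(\tilde U_1,\dots,\tilde U_\nu)\le\delta,
\end{equation}
then there are bubbles $U_1,\dots,U_\nu$ whose superposition $\sigma_k$ and interaction $Q$ satisfy
\begin{equation}\label{main-ineq}
\|Du-D\sigma_k\|_p^{\max\{1,p-1\}}+Q\le C\,\Gamma(u).
\end{equation}
Moreover, $\Gamma(\sigma_k)\le CQ$ for every family of $\nu$ bubbles.
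\end{theorem}

For $\nu=1$, \eqref{main-ineq} is the inequality \eqref{LZ}. Together with Theorem \ref{struwe} we obtain a two-sided estimate of the residual, which answers the question of \cite{ACG} in the Euclidean case.

\begin{corollary}\label{cor}
Let $k\ge n^2$. Every nonnegative $u\in\W$ with energy as in \eqref{window} satisfies
\[
\frac1C\inf\Big\{\|Du-D\sigma_k\|_p^{\max\{1,p-1\}}+Q\Big\}\le\Gamma(u)\le C\inf\Big\{\|Du-D\sigma_k\|_p^{\min\{1,p-1\}}+Q\Big\},
\]
where the infima are taken over all families of $\nu$ bubbles and $C=C(n,p,\nu,r,k)$.
\end{corollary}

Fewer than $n^2$ steps are needed. To say how many, set
\[
\zeta_k(t):=\begin{cases}t,& n<p+kpq,\\ t\,(1+|\log t|)^{1/p},& n=p+kpq,\\ t^{\frac1p+\frac{kp}{n-p}},& n>p+kpq.\end{cases}
\]

\begin{theorem}\label{fine}
Let $\nu,k\ge1$. There are $\delta,C>0$, depending only on $n,p,\nu,r,k$, such that under \eqref{near} one can find bubbles $U_1,\dots,U_\nu$ for which $Q\le C\Gamma(u)$ and the following holds.
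\begin{enumerate}
\item For $1<p\le2$, we have $\|Du-D\sigma_k\|_p\le C\zeta_k(\Gamma(u))$.
\item For $p>2$, inequality \eqref{main-ineq} holds provided that $k>1+\frac{2n}p(n-p-pq)$.
\end{enumerate}
\end{theorem}

In particular, one step suffices for \eqref{main-ineq} whenever $n<p+pq$, which includes all $p$ when $n\le5$. For $p=2$, $r=2^*-1$ and $k=1$, part (1) gives a new proof of the estimates of \cite{FG,DSW}. Our last result shows that the rates cannot be improved. Let $\mathcal M_{\nu,k}$ be the set of all functions $\sigma_k$ built from $\nu$ bubbles, and let distances be measured by $\|D\cdot\|_p$.

\begin{theorem}\label{sharp}
Let $\nu\ge2$ and $k\ge1$. For each statement below there are $c>0$ and a sequence of positive functions $u$, satisfying \eqref{near} with $\delta\to0$, along which $0<\Gamma(u)\to0$ and the statement holds.
\begin{enumerate}
\item $\dist(u,\mathcal M_{\nu,k})^{\max\{1,p-1\}}\ge c\,\Gamma(u)$.
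\item If $r>1$ and $n\ge p+kpq$, then $\dist(u,\mathcal M_{\nu,k})\ge c\,\zeta_k(\Gamma(u))$.
\item If $p\ne2$, then the distance from $u$ to the sums of $\nu$ bubbles is at least $c\,\Gamma(u)^{1/p}$.
\end{enumerate}
\end{theorem}

Thus, for $p\le2$, $r>1$ and $\nu\ge2$, inequality \eqref{main-ineq} holds if and only if $k>\frac{n-p}{pq}$. For $p>2$, part (2) shows that $k\ge\frac{n-p}{p^2(p-1)}$ is necessary, so again no fixed $k$ works in all dimensions. We do not determine the least possible $k$ when $p>2$ and $n\ge p+pq$.

As in \cite{DSW}, the proof passes through a function $w$ that solves the equation up to finitely many multipliers; for $p=2$ the bound $\|Du-Dw\|_2\lesssim\Gamma(u)$ for such an implicitly defined function is contained in that paper. We compare $u$ with $w$ by a nonlinear spectral gap inequality, proved by compactness as in \cite{FZ,LZ}. Three further ingredients address the obstacles above. First, we bound $Q$ by cutting $w$ at the height $(1+t)U_i$. This turns the influence of the other bubbles into a positive measure, which dominates the nonlinear error when $t$ is small. Second, each application of $T$ improves the integrability of the relative error $\log(\sigma_k/w)$. Here we use the test functions of D\'iaz and Sa\'a \cite{DSa} and the truncation method for measure data \cite{BG}; the idea of improving a bubble ansatz by solving a Poisson equation appears, for the Lane--Emden system, in \cite{KP}. Third, for $p>2$ we prove a capacitary inequality with weight $|Dw|^{p-2}$ that is uniform under bubbling. For a fixed solution on a bounded domain, inequalities with this weight go back to Damascelli and Sciunzi \cite{DS}.

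Section 2 contains vector inequalities and potential estimates, and Section 3 the spectral gap and the construction of $w$. Relative errors and interactions are estimated in Sections 4 and 5. The theorems are proved in Sections 6 and 7, and the capacitary inequality for $p>2$ in the appendix.

\medskip
\noindent{\bf Notation}. We set $\alpha=\frac{n-p}{p-1}$, $B_\rho=B(0,\rho)$, and for a family of bubbles
\[
V=\sum_iU_i,\qquad d\mu=V^{p^*}dx,\qquad d_i(x)=\ell_i+|x-z_i|,\qquad H_i=\ell_i^{\alpha/p}d_i^{-\alpha-1},\qquad H=\max_iH_i .
\]
Then $U_i\sim d_iH_i$ and $|DU_i|\lesssim H_i$. To work \emph{in the $i$-th frame} means to apply the symmetry $v\mapsto\ell_i^{(n-p)/p}v(z_i+\ell_i\,\cdot)$, which turns $U_i$ into $U$.

We argue along sequences with $Q\to0$, omit their index, and pass to subsequences freely. The notation $a\lesssim b$ means $a\le Cb$ for all large indices, with $C$ independent of the index, and $a\sim b$ means $a\lesssim b\lesssim a$. The constant may depend on the sequence. This is enough for the theorems, because the failure of a uniform estimate produces a sequence along which the ratio of its two sides tends to infinity.

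\section{Vector inequalities and potential estimates}

For $\xi,\eta\in\R^n$ and $u,v\in\W$ let
\[
A(\xi)=|\xi|^{p-2}\xi,\qquad \e(\xi,\eta)=(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\qquad E(u,v)=\int\e(Du,Dv)\,dx .
\]
We use without comment the standard inequalities
\[
\e(\xi,\eta)\sim(A(\xi)-A(\eta))\cdot(\xi-\eta)\sim|\eta|^p-|\xi|^p-pA(\xi)\cdot(\eta-\xi),\qquad |\xi-\eta|^p\lesssim\e(\xi,\eta)+|\xi|^p .
\]
On bounded subsets of $\W$, H\"older's and Sobolev's inequalities give
\begin{equation}\label{holder}
\|Du-Dv\|_p^{\max\{2,p\}}\lesssim E(u,v),\qquad \|P(u)-P(v)\|_{W^{-1,q}}\lesssim\|Du-Dv\|_p^{\min\{1,p-1\}} .
\end{equation}

\begin{lemma}\label{vector}
Let $\xi_0,\xi,\xi'\in\R^n$ with $\xi_0\ne0$.
\begin{enumerate}
\item For $p>1$, $\ |A(\xi)-A(\xi_0)-A'(\xi_0)(\xi-\xi_0)|\,|\xi_0|\le C\,\e(\xi,\xi_0)$.
\item For $p\ge2$ and $\epsilon>0$,
\[
|A(\xi')-A(\xi)-A'(\xi_0)(\xi'-\xi)|\,|\xi_0|\le\epsilon\min\big\{\e(\xi,\xi_0),(|\xi|+|\xi_0|)^{p-1}|\xi_0|\big\}+C(\epsilon)\,\e(\xi',\xi).
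\]
\end{enumerate}
The same holds for real numbers, with $p^*$ in place of $p$.
\end{lemma}

\begin{proof}
We may assume $|\xi_0|=1$. For $|\xi-\xi_0|\le\frac12$, (1) is Taylor's formula. Otherwise its left side is $\lesssim|\xi-\xi_0|^p\sim\e(\xi,\xi_0)$.

For (2) put $y=|\xi'-\xi|$, so that $\e(\xi',\xi)\sim|\xi|^{p-2}y^2+y^p$. If $|\xi-\xi_0|\le\frac14$, the minimum is comparable to $|\xi-\xi_0|^2$, and the left side is $\lesssim|\xi-\xi_0|y+y^2+y^p$. If $|\xi-\xi_0|>\frac14$, the minimum is comparable to $(1+|\xi|)^{p-1}$, and the left side is $\lesssim|\xi|^{p-2}y+y^{p-1}+y$. In both cases Young's inequality concludes.
\end{proof}

Besides the comparison principle, we need the following known facts.
\begin{enumerate}[(P1)]
\item (\cite{KM}) If $v\in\W$ and $-\Delta_pv=\m$ is a nonnegative measure, then
\[
v(x)\sim\mathbf W\m(x):=\int_0^\infty\big(\rho^{p-n}\m(B(x,\rho))\big)^{\frac1{p-1}}\frac{d\rho}\rho .
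\]
In particular, $\m(B(x,\rho))\lesssim\rho^{n-p}v(x)^{p-1}$.
\item (\cite{KuMi}) If moreover $p\ge2$, then $|Dv(x)|^{p-1}\lesssim\int|x-y|^{1-n}d\m(y)$.
\item (\cite{DB,To}) Local bounds on $v$ and $\Delta_pv$ imply local $C^{1,\beta}$ bounds on $v$, for some $\beta=\beta(n,p)>0$.
\item (\cite{KV}) A $p$-harmonic function in $\R^n\setminus\{0\}$ whose modulus is at most $C(1+|x|^{-\alpha})$ has the form $a|x|^{-\alpha}+b$.
\end{enumerate}

\begin{lemma}\label{wolff}
Let $U_1,\dots,U_\nu$ be any bubbles, and let $v\in\W$ solve $-\Delta_pv=f\ge0$. If $f\sim V^{p^*-1}$, then $v\sim V$. In particular $\sigma_k\sim V$ for each $k$. If $f\le V^{p^*-1}(1+L\mathbf 1_F)$ with $L$ fixed and $\mu(F)\to0$, then $v\le(C(n,p,\nu)+o(1))V$.
\end{lemma}

\begin{proof}
By (P1), $\mathbf W(U_i^{p^*-1})\sim U_i$, and $\mathbf W$ is additive up to constant factors. This gives the first claim. It also reduces the second to $\mathbf W(U^{p^*-1}\mathbf 1_F)=o(1)U$, given that $\epsilon:=\int_FU^{p^*-1}\to0$. Let $0<\theta<\frac12$. The radii $\rho<\theta(1+|x|)$ contribute at most $C\theta^qU(x)$, because $(1+|x|)^pU^{p^*-p}\lesssim1$. The other radii contribute at most $C\epsilon^{1/(p-1)}\theta^{-\alpha}U(x)$. Now let $\theta\to0$ slowly.
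\end{proof}

\begin{lemma}\label{geom}
Work in the $i$-th frame, and let $j\ne i$, $0<s\le1$ and $y=Q_{ij}s^{-\max\{1,p-1\}}$. The set $\{U_j>sU\}$ is contained either in $\{U\le Cy\}$, or in a ball $B(z_j,\rho)$ on which $U\sim U(z_j)$ and such that $\rho^{n-p}U(z_j)^p\le Cy$. Consequently,
\begin{equation}\label{geom-up}
\int_{\{U_j>sU\}}U^{p^*}\lesssim y^{\frac n{n-p}} .
\end{equation}
If $\ell_j\ge\ell_i$ and $Q_{ij}\to0$, then for every fixed $L$,
\begin{equation}\label{geom-low}
\int_{\{U_j>LU\}}U^{p^*}\gtrsim Q_{ij}^{\frac n{n-p}} .
\end{equation}
\end{lemma}

\begin{proof}
\noindent\textbf{Case (1): $\ell_j\ge1$.} Put $d=\ell_j+|z_j|$, so that $Q_{ij}\sim\ell_j^{\alpha/p}d^{-\alpha}$. In $B_{d/2}$ we have $U_j\sim Q_{ij}$, and outside it $U\lesssim Q_{ij}$. Hence the first alternative holds. Let $R=Q_{ij}^{-1/\alpha}\sim d\ell_j^{-1/p}$. If $\ell_j\to\infty$, then $\{U_j>LU\}$ contains an annulus $B_{2CR}\setminus B_{CR}$. If $\ell_j$ is bounded, it contains a ball $B(z_j,cR)$, and $|z_j|\sim R$. This gives \eqref{geom-low}.

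\noindent\textbf{Case (2): $\ell_j<1$.} Put $d=1+|z_j|$, so that $Q_{ij}\sim\ell_j^{(n-p)/p}d^{-\alpha}$. The inequality $U_j(x)>sU(x)$ implies $|x-z_j|\le\epsilon(1+|x|)$ with $\epsilon=C\ell_j^{1/p}s^{-1/\alpha}$. Note that $\epsilon^{n-p}d^{-\alpha}\sim Q_{ij}s^{1-p}\le y$. If $\epsilon\le\frac12$, then $1+|x|\sim d$ on this set, and the second alternative holds with $\rho\sim\epsilon d$ as long as $\epsilon$ is below a small constant. If $\epsilon\gtrsim1$, then $1+|x|\gtrsim d/\epsilon$, so $U(x)\lesssim\epsilon^\alpha d^{-\alpha}$. For $p\ge2$ this is $\lesssim y$, since $\alpha\le n-p$. For $p<2$ it is comparable to $\ell_j^{\alpha/p}d^{-\alpha}/s\lesssim y$, since $\alpha>n-p$.

Finally, \eqref{geom-up} follows from $\int_{\{U\le y\}}U^{p^*}\lesssim y^{n/(n-p)}$.
\end{proof}

\section{Spectral gap estimate near several bubbles}

Consider a sequence of families with $Q\to0$. We may assume that $\ell_1\le\dots\le\ell_\nu$, and that all the quantities $\ell_j/\ell_i$ and $(z_j-z_i)/\ell_i$ converge or tend to infinity. Let $\Sigma$ consist of $0$ and of the finite limits of $(z_j-z_i)/\ell_i$ with $\ell_j=o(\ell_i)$. In the $i$-th frame, $U_j\to0$ in $C^1_\loc(\R^n\setminus\Sigma)$ for $j\ne i$. For a compact set $K\subset\R^n\setminus\Sigma$, we call the sets $z_i+\ell_iK$ the \emph{cores}. They are eventually disjoint, and for large $K$ their complement carries an arbitrarily small part of $\int|DV|^p+V^{p^*}$.

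\subsection{The linearized operator}
Let $\mathcal H$ be the space of $\varphi\in W^{1,2}_\loc(\R^n\setminus\{0\})$ with
\[
\int|DU|^{p-2}|D\varphi|^2+\big(|DU|^pU^{-2}+U^{p^*-2}\big)\varphi^2<\infty,
\]
and define
\[
\B(\varphi,\psi)=\int A'(DU)D\varphi\cdot D\psi-(p^*-1)U^{p^*-2}\varphi\psi,\qquad \mathcal L\varphi=-\dv(A'(DU)D\varphi)-(p^*-1)U^{p^*-2}\varphi .
\]
The space $\mathcal D$ of functions in $C_c^\infty(\R^n)$ that are constant near $0$ is dense in $\mathcal H$. Indeed, one can cut off at infinity because $|DU|/U\sim1/|x|$ there. Near $0$, one interpolates between $\varphi$ and its mean on $B_{2\rho}\setminus B_\rho$ and uses Poincar\'e's inequality on this annulus.

Let $Z_1$ be the multiple of $x\cdot DU+\frac{n-p}pU$ for which $Z_1/U\to1$ at infinity, and let $Z_2,\dots,Z_{n+1}$ be the partial derivatives of $U$. Then $\B(Z_a,\cdot)=0$ for $a\ge1$. By \cite[Proposition 3.6]{FZ} (see also \cite{FN,PV}), $\B(\varphi,\varphi)>0$ for every nonzero $\varphi\in\mathcal H$ that is orthogonal to $U,Z_1,\dots,Z_{n+1}$ in $L^2(\R^n;U^{p^*-2})$.

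Since $\B(U,U)<0$, the form $\B$ is negative at some element of $\mathcal D$. Now $Z_1(0)\ne0$, and points have zero $W^{1,2}$-capacity. So a modification that is small in $\mathcal H$, followed by a normalization, yields a compactly supported $Z_0$ with $\B(Z_0,Z_0)=-1$ which is smooth away from $0$ and is a constant multiple of $Z_1$ near each point of $\Sigma$. Then $\psi_0:=\mathcal LZ_0$ belongs to $C_c^\infty(\R^n\setminus\Sigma)$. We also choose $\psi_1,\dots,\psi_{n+1}\in C_c^\infty(\R^n\setminus\Sigma)$ dual to the $Z_b$, so that for $0\le b\le n+1$
\[
\la\psi_0,Z_b\ra=-\delta_{0b},\qquad \la\psi_a,Z_b\ra=\delta_{ab}\quad(a\ge1).
\]
The functions $Z=Z_0,Z_1$ satisfy
\begin{equation}\label{tame}
|Z|\lesssim U,\qquad |DZ|\lesssim|DU| .
\end{equation}
Hence the identities $\B(\varphi,Z_0)=\la\psi_0,\varphi\ra$ and $\B(\varphi,Z_1)=0$ extend to all $\varphi\in\W$.

\begin{lemma}\label{linear}
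$\B(\varphi,\varphi)+2\sum_{a=0}^{n+1}\la\psi_a,\varphi\ra^2>0$ for every nonzero $\varphi\in\mathcal H$.
\end{lemma}

\begin{proof}
Put $\varphi'=\varphi+\la\psi_0,\varphi\ra Z_0$. Then $\B(\varphi',Z_0)=0$ and $\B(\varphi,\varphi)=\B(\varphi',\varphi')-\la\psi_0,\varphi\ra^2$. As $\B\ge0$ on $U^\perp$, we have $Z_0\notin U^\perp$, so $\varphi'-sZ_0\in U^\perp$ for some $s$. The value of $\B$ at this function is $\B(\varphi',\varphi')-s^2$. Thus $\B(\varphi',\varphi')\ge0$, with equality only if $\varphi'\in{\rm span}\{Z_1,\dots,Z_{n+1}\}$. The claim follows.
\end{proof}

Let $\psi_{ia}$ be the function for which $\la\psi_{ia},v\ra$ equals $\la\psi_a,v\ra$ computed in the $i$-th frame. It is supported in an $i$-th core, and $|\psi_{ia}|\lesssim U_i^{p^*-1}$.

\begin{definition}
A sequence $w\in\W$ is \emph{admissible} if $w\sim V$, $\|Dw-DV\|_p\to0$, and
\[
P(w)=\sum_{i,a}c_{ia}\psi_{ia}\qquad\text{with }c=(c_{ia})\to0 .
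\]
\end{definition}

For such $w$, the function $f:=-\Delta_pw$ satisfies $f\sim V^{p^*-1}$. By (P3), $w\in C^1(\R^n)$ and $w\to U$ in $C^1_\loc(\R^n\setminus\Sigma)$ in each frame. By (P2),
\begin{equation}\label{lip}
|Dw|\lesssim H\qquad\text{if }p\ge2 .
\end{equation}
The constant sequence $w=U$, with $\nu=1$ and the same $\Sigma$ and $\psi_a$, is also regarded as admissible.

\subsection{Hardy and capacitary inequalities}
Set
\[
\gamma_0=\frac{\min\{p,q\}}n,\qquad \gamma=\frac pn\ \text{ if }p\le2,\qquad \gamma=\frac1{2n^2}\ \text{ if }p>2 .
\]

\begin{lemma}\label{cap}
Let $w$ be admissible, let $G\ge|Dw|/w$ be measurable, and let $0\le\theta\le1$ with $w\theta\in\W$. Then
\[
\mu(\{\theta=1\})^{1-\gamma}\lesssim\int w^p\big(G^{p-2}|D\theta|^2+G^p\theta^2\big)dx+\int\theta^2d\mu .
\]
If $w=U$, this holds with $\gamma_0$ in place of $\gamma$.
\end{lemma}

For $p\le2$ this follows from \eqref{sob} applied to $w\theta^{2/p}$, because $\theta^{2-p}|D\theta|^p\le G^{p-2}|D\theta|^2+G^p\theta^2$. The case $p>2$ is proved in the appendix.

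\begin{lemma}\label{hardy}
Let $w$ be admissible, $\varphi\in\W$, $\tau=\varphi/w$, $E=E(w+\varphi,w)$ and $s=\min\{p,2\}$. Then, for $0<t\le1$,
\begin{gather}
\int\big(|Dw|^p+w^{p^*}\big)\min\{\tau^2,|\tau|^s\}\lesssim E,\label{h1}\\
\int_{\{|\tau|\ge t\}}|\varphi|^{p^*}\le C(t)E^{\frac n{n-p}},\qquad \mu(\{|\tau|\ge t\})^{1-\gamma}\lesssim t^{-2}E .\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{h1} we may assume $\varphi\in C_c^\infty$, by Fatou's lemma. The function $\Psi(\tau)=(1+\tau^2)^{s/2}-1$ satisfies $\tau\Psi'-\Psi\sim\Psi\sim\min\{\tau^2,|\tau|^s\}$, and $|\Psi'(\tau)|y\le\epsilon\Psi(\tau)+C(\epsilon)\Psi(y)$ for $y\ge0$. Testing $-\Delta_pw=f$ with $w\Psi(\tau)$ gives
\[
\int|Dw|^p(\tau\Psi'-\Psi)+fw\Psi=\int\Psi'(\tau)A(Dw)\cdot D\varphi .
\]
Taking $y=|D\varphi|/|Dw|$ and using $|Dw|^p\Psi(y)\lesssim\e(Dw+D\varphi,Dw)$, we get \eqref{h1}.

By \eqref{h1}, $\int_{\{|\tau|>t/2\}}|D\varphi|^p+|Dw|^p\le C(t)E$. So the first bound in \eqref{h2} follows from \eqref{sob} applied to $(|\varphi|-tw/2)_+$. The second follows from \eqref{h1} and Lemma \ref{cap}, with $\theta=\min\{|\tau|/t,1\}$ and $G=(|Dw|+|D\varphi|)/w$.
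\end{proof}

\subsection{The nonlinear gap and the construction of $w$}

\begin{prop}\label{gap}
Let $w$ be admissible and $\|D\varphi\|_p\to0$. Then
\[
\la P(w+\varphi)-P(w),\varphi\ra+2\sum_{i,a}\la\psi_{ia},\varphi\ra^2\gtrsim E(w+\varphi,w).
\]
In particular, there are $\epsilon_0,\kappa_0>0$ such that
\begin{equation}\label{gap1}
\la P(U+\varphi),\varphi\ra+2\sum_a\la\psi_a,\varphi\ra^2\ge\kappa_0E(U+\varphi,U)\qquad\text{whenever }\|D\varphi\|_p\le\epsilon_0 .
\end{equation}
\end{prop}

\begin{proof}
Put $\epsilon^2=E(w+\varphi,w)\to0$. Suppose that $\epsilon>0$ and that the left side is at most $o(\epsilon^2)$. Let $s$ and $\tau$ be as in Lemma \ref{hardy}.

Work in the $i$-th frame. On a compact set $K\subset\R^n\setminus\Sigma$ we have $|Dw|\sim1$, so by \eqref{h1} the functions $\varphi/\epsilon$ are bounded in $W^{1,s}_\loc(\R^n\setminus\Sigma)$. Let $\hat\varphi_i$ be their weak and a.e.\ limit. The set $K\cap\{|D\varphi|>\sqrt\epsilon\}$ has measure $O(\epsilon)$. On the rest of $K$, $D\varphi/\epsilon$ is bounded in $L^2$ and
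\[
(A(Dw+D\varphi)-A(Dw))\cdot D\varphi=(1+o(1))A'(DU)D\varphi\cdot D\varphi .
\]
By weak lower semicontinuity on the cores,
\begin{equation}\label{gap-a}
\liminf\epsilon^{-2}\int(A(Dw+D\varphi)-A(Dw))\cdot D\varphi\ge\sum_i\int A'(DU)D\hat\varphi_i\cdot D\hat\varphi_i .
\end{equation}
Together with \eqref{h1}, Fatou's lemma and the removability of points for $W^{1,2}$, this shows that $\hat\varphi_i\in\mathcal H$.

Next we claim that
\begin{equation}\label{gap-b}
\epsilon^{-2}\int\big(|w+\varphi|^{p^*-2}(w+\varphi)-w^{p^*-1}\big)\varphi\to(p^*-1)\sum_i\int U^{p^*-2}\hat\varphi_i^2 .
\end{equation}
The set $\{|\tau|\ge1\}$ contributes $o(1)$, by the first bound in \eqref{h2}. On its complement the integrand is $\lesssim V^{p^*}\tau^2/\epsilon^2$. By the second bound, the functions $\mathbf 1_{\{|\tau|<1\}}\tau^2/\epsilon^2$ are uniformly $\mu$-integrable. So only the cores matter, and there Vitali's theorem gives \eqref{gap-b}.

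From \eqref{gap-a} and \eqref{gap-b} we get $\sum_i\big(\B(\hat\varphi_i,\hat\varphi_i)+2\sum_a\la\psi_a,\hat\varphi_i\ra^2\big)\le0$. By Lemma \ref{linear}, all $\hat\varphi_i$ vanish. But then our assumption and \eqref{gap-b} give $E(w+\varphi,w)=o(\epsilon^2)$, which is absurd.
\end{proof}

\begin{prop}\label{exist}
Let $t_{ia}\to\la\psi_a,U\ra$. There is an admissible $w$ with $c_{ia}=3(t_{ia}-\la\psi_{ia},w\ra)$.
\end{prop}

\begin{proof}
Let $L=L(n,p,\nu)$ be large, and put
\[
g(x,s)=\big(\min\{\max\{s,V(x)/L\},LV(x)\}\big)^{p^*-1},\qquad \Phi(x,s)=\int_{V(x)}^sg(x,s')\,ds' .
\]
Then $|\Phi(x,s)|\lesssim V^{p^*-1}|s-V|$ and $p^*\Phi(x,s)\le|s|^{p^*}-V^{p^*}$. The functional
\[
J(v)=\frac1p\int|Dv|^p-\int\Phi(x,v)+\frac32\sum_{i,a}\big(\la\psi_{ia},v\ra-t_{ia}\big)^2
\]
is weakly lower semicontinuous. Let $w$ minimize it on the ball $\|Dv-DV\|_p\le\epsilon_0$.

\noindent\textbf{Step 1: $\|Dw-DV\|_p\to0$.} Let $W_i$ be the weak limit of $w$ in the $i$-th frame. Then $\|DW_i-DU\|_p\le\epsilon_0$. Since the cores are disjoint, $\Lambda:=\lim\|Dw\|_p^p-\sum_i\|DW_i\|_p^p\ge0$. Define
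\[
J_\infty(W)=\frac1p\int|DW|^p-\frac1{p^*}\int(|W|^{p^*}-U^{p^*})+\frac32\sum_a\la\psi_a,W-U\ra^2 .
\]
The integral of $|\Phi(x,w)|$ outside large cores is small, and on the cores we may pass to the limit by Rellich's theorem. Hence
\[
\nu J_\infty(U)=\lim J(V)\ge\liminf J(w)\ge\frac\Lambda p+\sum_iJ_\infty(W_i).
\]
Integrating \eqref{gap1} along rays shows that $J_\infty(W)>J_\infty(U)$ if $0<\|DW-DU\|_p\le\epsilon_0$. So $W_i=U$ and $\Lambda=0$. It follows that
\[
E(w,V)\sim\int|Dw|^p-|DV|^p-pA(DV)\cdot D(w-V)\to0 .
\]

\noindent\textbf{Step 2: the truncation is inactive.} By Step 1, $w$ is an interior minimizer. Thus $-\Delta_pw=g(x,w)+\sum c_{ia}\psi_{ia}$, with $c$ as stated and $c\to0$. The right side is comparable to $V^{p^*-1}$, so $w\sim V$, and $w\to U$ locally uniformly outside $\Sigma$ in each frame. As $\mu(\{w>2V\})\to0$, Lemma \ref{wolff} gives $w\le C(n,p,\nu)V$. In the $i$-th frame, take $\rho\in[1,2]$ with $\partial B_\rho\cap\Sigma=\emptyset$. Then $w\ge U(2)/2$ on $\partial B_\rho$, and by comparison $w\ge\frac12U(2)\min\{1,|x|^{-\alpha}\}$. Hence $w\ge V/C(n,p,\nu)$. These constants do not depend on $L$, so $g(x,w)=w^{p^*-1}$.
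\end{proof}

\section{Relative error estimates}

Let $w$ be admissible. Let $v\in\W$ be continuous, with $v\sim w$, and suppose that $-\Delta_pv$ is a nonnegative measure. In this section we write
\[
\tau=\log\frac vw,\qquad G=\frac{|Dv|}v+\frac{|Dw|}w,\qquad \varpi=w\,|\Delta_pv-\Delta_pw| .
\]
Thus $\tau$ is bounded and $\varpi$ is a finite measure. For $0\le a\le1$ we use the weak-type norms
\[
[g]_a=\sup_F\ \mu(F)^{-a}\int_F|g|\,d\mu .
\]
As $\mu(\R^n)\sim1$, we have $[g]_a\lesssim[g]_b$ for $a\le b$.

\begin{lemma}\label{picone}
Let $h$ be nondecreasing and Lipschitz on $[0,\infty)$ with $h(0)=0$, let $\theta$ be a Lipschitz function of $\tau$, and let $s>0$. Then, with constants independent of $h$, $\theta$ and $s$,
\begin{gather}
\int w^pG^{p-2}|D\tau|^2h'(|\tau|)\,dx+\int h(|\tau|)|\tau|\,d\mu\lesssim\int h(|\tau|)\,d\varpi,\label{r1}\\
\int w^pG^p\theta^2dx\lesssim\int w^pG^{p-2}|D\theta|^2dx+\int\theta^2(d\mu+d\varpi),\label{r2}\\
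s\,\mu(\{|\tau|>2s\})^{1-\gamma}\lesssim\varpi(\{|\tau|>s\}).\label{r3}
\end{gather}
If $w=U$, then \eqref{r3} holds with $\gamma_0$ in place of $\gamma$.
\end{lemma}

\begin{proof}
Put $\xi=Dv/v$, $\eta=Dw/w$ and $h=h(\tau_+)$. A computation gives
\begin{multline*}
A(Dv)\cdot D(vh)-A(Dw)\cdot D(we^{p\tau}h)\\
=v^p\Big[(h'+ph)(A(\xi)-A(\eta))\cdot(\xi-\eta)-h\big(|\eta|^p-|\xi|^p-pA(\xi)\cdot(\eta-\xi)\big)\Big]
\end{multline*}
on $\{\tau>0\}$. By convexity this is at least $v^ph'(A(\xi)-A(\eta))\cdot(\xi-\eta)\sim w^pG^{p-2}|D\tau|^2h'$. The integral of the left side equals
\[
\int vh\,\big(-\Delta_pv-e^{(p-1)\tau}f\big)\le C\int h\,d\varpi-\frac1C\int h\tau\,d\mu .
\]
Exchanging the roles of $v$ and $w$ in the test functions gives the same estimate on $\{\tau<0\}$. This proves \eqref{r1}.

To get \eqref{r2}, test the equations of $v$ and $w$ with $v\theta^2$ and $w\theta^2$, add, and apply the Cauchy--Schwarz inequality.

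For \eqref{r3} we may assume $s\lesssim1$. Take $\theta=h(|\tau|)=\min\{(|\tau|/s-1)_+,1\}$. By \eqref{r1} and \eqref{r2}, the right side in Lemma \ref{cap} is $\lesssim s^{-1}\varpi(\{|\tau|>s\})$.
\end{proof}

\begin{lemma}\label{smooth}
The following estimates hold.
\begin{enumerate}
\item If $0\le a<1-\gamma$ and $\varpi(F)\le\eta\,\mu(F)^a$ for all $F$, then $[\tau]_{a+\gamma}\lesssim\eta$. If $w=U$, this holds with $\gamma_0$ in place of $\gamma$.
\item If $p\le2$, then $\|Dv-Dw\|_p^p\lesssim\int|\tau|^{p-1}d\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $b=a+\gamma$ and $\Lambda=\sup_ss\,\mu(\{|\tau|>s\})^{1-b}$, which is finite. By \eqref{r3},
\[
\mu(\{|\tau|>2s\})^{1-\gamma}\lesssim\frac\eta s\Big(\frac\Lambda s\Big)^{\frac a{1-b}} .
\]
Since $\frac{1-\gamma}{1-b}=1+\frac a{1-b}$, this gives $\Lambda\lesssim\eta$. Finally $[\tau]_b\lesssim\Lambda$, because $0<b<1$.

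(2) We have
\[
|Dv-Dw|^p\lesssim w^p(|D\tau|^p+G^p|\tau|^p),\qquad |D\tau|^p\le G^{p-2}|\tau|^{p-2}|D\tau|^2+G^p|\tau|^p .
\]
Apply \eqref{r1} with $h(s)=(s^{p-1}-\epsilon)_+$ and let $\epsilon\to0$. Then do the same with \eqref{r2} and $\theta=(|\tau|^{p/2}-\epsilon)_+$.
\end{proof}

\section{Interaction estimates}

Let $w$ be admissible and fix $t>0$. In the $i$-th frame we define
\[
v_i=\min\{w,(1+t)U\},\qquad \varphi_i=v_i-U,\qquad F_i=\{w\ge(1+t)U\} .
\]
The set $F_i$ is eventually disjoint from the $i$-th core and contains the other cores. Hence $v_i\sim U$, and $v_i\to U$ both in $\W$ and in $C^1_\loc(\R^n\setminus\Sigma)$. Since $v_i$ is a minimum of supersolutions, $\m_i=-\Delta_pv_i$ is a nonnegative measure. It equals $f\,dx$ outside the closed set $F_i$, so
\begin{equation}\label{eq-v}
P(v_i)=\sum_ac_{ia}\psi_a+\varrho_i,\qquad \varrho_i:=\mathbf 1_{F_i}\big(\m_i-v_i^{p^*-1}dx\big).
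\end{equation}
Set
\[
E_i=E(v_i,U),\qquad M_i=\int U^{p^*-1}|\varphi_i|,\qquad N_i=\int_{F_i}U\,d\m_i+\int_{F_i}U^{p^*}dx .
\]
Then $\int U\,d|\varrho_i|\lesssim N_i$. By Lemma \ref{vector}(1) and \eqref{h1}, every $Z$ as in \eqref{tame} satisfies
\begin{equation}\label{taylor}
|\la P(v_i),Z\ra-\B(\varphi_i,Z)|\lesssim E_i,
\end{equation}
with a constant that is uniform for $t\le1$. We may apply Section 4 to the pair $(v_i,U)$. In that case $d\mu=U^{p^*}dx$, $|\tau|\sim|\varphi_i|/U$ and
\begin{equation}\label{varpi}
\varpi\lesssim(|\tau|+|c|)\mu+U|\varrho_i| .
\end{equation}
So Lemma \ref{smooth}(1) with $a=0$ gives, with respect to this measure $\mu$,
\begin{equation}\label{weak-i}
[\log(v_i/U)]_{\gamma_0}\lesssim M_i+N_i+|c| .
\end{equation}

\begin{lemma}\label{compact}
Suppose that $M_i+|c|\le\eta$, $0<\eta\to0$ and $N_i=o(\eta)$. Then, along a subsequence, $c_{ia}/\eta\to\hat c_{ia}$ and $\varphi_i/\eta\to\hat\varphi_i$ in $L^1(\R^n;U^{p^*-1})$, where $\hat\varphi_i\in\mathcal H$ and
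\[
\B(\hat\varphi_i,Z)=\sum_a\hat c_{ia}\la\psi_a,Z\ra\qquad\text{for all }Z\in\mathcal H .
\]
\end{lemma}

\begin{proof}
We use the notation of \eqref{varpi}. By \eqref{weak-i}, the functions $\tau/\eta$ are uniformly $\mu$-integrable. By \eqref{r1} with $h(s)=\min\{s,L\eta\}$, their truncations at any fixed level $L$ are bounded in $W^{1,2}_\loc(\R^n\setminus\Sigma)$. Hence $\tau/\eta\to\hat\tau$ a.e.\ and in $L^1(\mu)$, and $\varphi_i/\eta\to\hat\varphi_i:=U\hat\tau$. Since $N_i=o(\eta)$, inequality \eqref{r3} becomes in the limit
\[
s\,\mu(\{|\hat\tau|>2s\})^{1-\gamma_0}\lesssim\int_{\{|\hat\tau|\ge s\}}(|\hat\tau|+1)\,d\mu .
\]
Thus $\hat\tau\in L^{b,\infty}(\mu)$ for $b=\frac1{1-\gamma_0}$, and whenever this holds for some $b>1$, it holds for $\frac b{1-\gamma_0}$. Therefore $\hat\tau\in L^2(\mu)$.

Now divide \eqref{r1} and \eqref{r2} by $\eta^2$, with $\theta=h(|\tau|)=\min\{|\tau|,L\eta\}$, and pass to the limit. We get
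\[
\int_{\{|\hat\tau|<L\}}|DU|^{p-2}U^2|D\hat\tau|^2+|DU|^p\hat\tau^2\lesssim\int(\hat\tau^2+|\hat\tau|)\,d\mu
\]
uniformly in $L$, so $\hat\varphi_i\in\mathcal H$.

By \eqref{gap1} and \eqref{eq-v}, $E_i\lesssim|c|M_i+N_i+M_i^2=o(\eta)$. For $Z\in\mathcal D$ we have $\B(\varphi_i,Z)=\int\varphi_i\mathcal LZ$ and $|\mathcal LZ|\lesssim U^{p^*-1}$. So the limit equation follows from \eqref{eq-v}, \eqref{taylor} and the density of $\mathcal D$.
\end{proof}

\begin{prop}\label{inter}
Let $w$ be given by Proposition \ref{exist}, with $t_{ia}=\la\psi_a,U\ra$ for all $a\ge1$. Put $c_*=\max_i(|c_{i0}|+|c_{i1}|)$.
\begin{enumerate}
\item If $t$ is small enough, then $Q+|c|+\sum_i(E_i+M_i+N_i)\lesssim c_*$.
\item If also $t_{i0}=\la\psi_0,U\ra$ for all $i$, then $|c|\lesssim Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $v_i=w$ on the $i$-th core, the hypothesis says that
\begin{equation}\label{orth}
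c_{ia}=-3\la\psi_a,\varphi_i\ra\qquad\text{for }a\ge1,
\end{equation}
and in (2) the same holds for $a=0$.

\noindent\textbf{Step 1: the bound on $Q$, $E_i$ and $N_i$.} Until $t\le1$ is fixed, the constants below do not depend on it. Work in the $i$-th frame and put $Q_i=\sum_{j<i}Q_{ij}$. By \eqref{h2},
\begin{equation}\label{Fi}
\int_{F_i}U^{p^*}\le C(t)E_i^{\frac n{n-p}}=o(E_i).
\end{equation}
Fix a ball $B_L$ that contains $\Sigma$ and the support of $Z_0$, and outside of which $Z_1\ge U/2$. As $v_i=w$ near $\partial B_L$, we have $\m_i(B_L)=\int_{B_L}f$. For each $j$, either $U_j\lesssim U$ on $B_L$, or $\ell_j\to0$ and $z_j$ is bounded. In the latter case $j<i$ and $\int U_j^{p^*-1}\sim Q_{ij}$. Therefore
\begin{equation}\label{core}
\m_i(F_i\cap B_L)=\int_{F_i\cap B_L}f\lesssim E_i+Q_i .
\end{equation}

We now test \eqref{eq-v} three times. Take first $Z=Z_1$ in \eqref{taylor}. Since $\B(\varphi_i,Z_1)=0$ and $\m_i\ge0$, \eqref{Fi} and \eqref{core} give
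\begin{equation}\label{N}
N_i\lesssim|c_{i1}|+Q_i+E_i .
\end{equation}
Taking $Z=Z_0$ gives $|\la\psi_0,\varphi_i\ra|\lesssim|c|+Q_i+E_i$. Finally we test with $\varphi_i$, which equals $tU$ on $F_i$. By \eqref{gap1} and \eqref{orth},
\[
E_i\lesssim tN_i+(|c|+Q_i+E_i)^2 .
\]
Fix $t$ so small that the term $tN_i$ can be absorbed in \eqref{N}. Then
\[
N_i+E_i\lesssim|c_{i1}|+Q_i+|c|^2 .
\]
On the other hand, $F_i\supset\{U_j>CU\}$ for every $j\ne i$. So \eqref{geom-low} and \eqref{Fi} give $Q_{ij}\lesssim E_i$ for $j>i$. By induction on $i$,
\begin{equation}\label{step1}
Q+\sum_i(N_i+E_i)\lesssim c_*+|c|^2 .
\end{equation}

\noindent\textbf{Step 2: proof of (1).} It remains to show that $\eta:=|c|+\sum_iM_i\lesssim c_*$. If not, then $c_*=o(\eta)$ along a subsequence, and $N_i=o(\eta)$ by \eqref{step1}. Lemma \ref{compact} applies, with $\hat c_{i0}=0$. Taking $Z=Z_b$, $b\ge1$, in the limit equation gives $\hat c_{ib}=0$. Thus $\B(\hat\varphi_i,\cdot)=0$, and in particular $\la\psi_0,\hat\varphi_i\ra=0$. By \eqref{orth} and Lemma \ref{linear}, $\hat\varphi_i=0$. Hence $\eta=o(\eta)$, a contradiction.

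\noindent\textbf{Step 3: proof of (2).} In this step we take instead $t$ so large that $F_i\subset\bigcup_{j\ne i}\{U_j>U_i\}$. By (P1), $\m_i(B(x,\rho))\lesssim\rho^{n-p}U(x)^{p-1}$, and letting $\rho=2|x|\to\infty$ gives $\m_i(\R^n)\lesssim1$. So in both alternatives of Lemma \ref{geom}, with $s=1$, we get $\int_{\{U_j>U\}}U\,d\m_i\lesssim Q$. Together with \eqref{geom-up}, this gives $N_i\lesssim Q$.

If $Q=o(\eta)$ for $\eta=|c|+\sum_iM_i$, then Lemma \ref{compact} yields $\B(\hat\varphi_i,\hat\varphi_i)+3\sum_a\la\psi_a,\hat\varphi_i\ra^2=0$. By Lemma \ref{linear}, all $\hat\varphi_i$ and $\hat c_{ia}$ vanish, which is again a contradiction.
\end{proof}

We can now compare $w$ with the superpositions \eqref{sigma}.

\begin{prop}\label{iterate}
Let $w$ be as in Proposition \ref{inter}, and put $e_j=|\log(\sigma_j/w)|+|c|$. Then
\begin{equation}\label{ej}
[e_j]_b\lesssim|c|\qquad\text{whenever }0\le b<1\text{ and }b\le\gamma_0+j\gamma .
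\end{equation}
Moreover, for $k\ge1$ the following holds.
\begin{enumerate}
\item If $\gamma_0+(k-1)\gamma>1/p^*$, then $\|\sigma_{k-1}^{p^*-1}-f\|_{(p^*)'}\lesssim|c|$.
\item If $p\le2$, then $\|D\sigma_k-Dw\|_p\lesssim\zeta_k(|c|)$.
\end{enumerate}
\end{prop}

\begin{proof}
\noindent\textbf{Step 1: proof of \eqref{ej} and (1).} On the set where $U_i=\max_jU_j$ we have $w\sim V\sim U_i$. Hence, on this set,
\[
e_0\lesssim|c|+|\log(v_i/U_i)|+\sum_{j\ne i}(U_j/U_i)^{\max\{1,p-1\}} .
\]
By \eqref{geom-up}, the last term restricted to this set has $[\,\cdot\,]_{p/n}\lesssim Q$. So \eqref{weak-i} and Proposition \ref{inter}(1) give $[e_0]_{\gamma_0}\lesssim|c|$.

For the pair $(\sigma_j,w)$ with $j\ge1$, we have $\varpi=w|\sigma_{j-1}^{p^*-1}-f|\,dx\lesssim e_{j-1}\mu$. By Lemma \ref{smooth}(1),
\begin{equation}\label{gain}
[e_j]_{a+\gamma}\lesssim[e_{j-1}]_a\qquad\text{for }0\le a<1-\gamma,
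\end{equation}
and \eqref{ej} follows by induction. The decreasing rearrangement of a function $g$ with respect to $\mu$ satisfies $g^*(s)\le[g]_b\,s^{b-1}$. Hence $\|g\|_{L^{(p^*)'}(\mu)}\lesssim[g]_b$ if $b>1/p^*$, which gives (1).

\noindent\textbf{Step 2: proof of (2).} Now $\gamma=\gamma_0=p/n$, and we may assume $c\ne0$. By Lemma \ref{smooth}(2) and the Hardy--Littlewood inequality, for $0\le a<1-k\gamma$,
\begin{equation}\label{rearr}
\|D\sigma_k-Dw\|_p^p\lesssim\int_0^{\mu(\R^n)}(e_k^*)^{p-1}e_{k-1}^*\,ds,\qquad (e_k^*)^{p-1}e_{k-1}^*\lesssim[e_0]_a^p\,s^{p(a-a_*)-1},
\end{equation}
where $a_*=1-\frac1{p^*}-k\gamma$ and we used \eqref{gain}. The number $a_*-\gamma$ has the sign of $n-p-kpq$.

If $a_*<\gamma$, choose $b\in(1-\frac1{p^*},1)$ with $b\le(k+1)\gamma$. Then $b>\gamma$, and \eqref{ej} gives $[e_k]_b+[e_{k-1}]_{b-\gamma}\lesssim|c|$. So the integrand is $\lesssim|c|^ps^{p(b-1)-\gamma}$, which is integrable.

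If $a_*\ge\gamma$, put $s_0=|c|^{1/(1-\gamma)}$. Interpolating between $[e_0]_\gamma\lesssim|c|$ and $[e_0]_1\lesssim1$ gives $[e_0]_a\lesssim s_0^{1-a}$ for $a\ge\gamma$. So the integrand in \eqref{rearr} is
\[
\lesssim s_0^{p(1-a_*)}\Big(\frac s{s_0}\Big)^{p(a-a_*)}\frac1s,\qquad\text{where } s_0^{1-a_*}=|c|^{\frac1p+\frac{kp}{n-p}} .
\]
For $s<s_0$ we take $a$ slightly larger than $a_*$, and for $s>s_0$ we take $a=\gamma$. The integral is then $\lesssim\zeta_k(|c|)^p$; the logarithm appears exactly when $a_*=\gamma$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{fine}}

\begin{proof}[Proof of Theorem \ref{fine}]
Consider a sequence satisfying \eqref{near} with $\delta\to0$, and choose $\Sigma$ and $\psi_a$ for the bubbles $\tilde U_i$. In the frame of $\tilde U_i$, the maps
\[
(z,\ell)\mapsto\big(\la\psi_a,\ell^{\frac{n-p}p}u(z+\ell\,\cdot)-U\ra\big)_{a\ge1}
\]
converge in $C^1$ near $(0,1)$ to a map that vanishes at $(0,1)$ and has invertible differential there. So they have zeros that tend to $(0,1)$. These define bubbles $U_i$, with the same set $\Sigma$, such that $Q\to0$, $\|Du-DV\|_p\to0$ and $\la\psi_{ia},u\ra=\la\psi_a,U\ra$ for $a\ge1$.

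Let $w$ be given by Proposition \ref{exist} with $t_{ia}=\la\psi_{ia},u\ra$. Put $\varphi=u-w$ and $\Gamma=\Gamma(u)$; note that $\Gamma\to0$ by \eqref{holder}. Since $c_{ia}=3\la\psi_{ia},\varphi\ra$, Proposition \ref{gap} gives
\begin{equation}\label{basic}
E(u,w)+|c|^2\lesssim\la P(u)-P(w),\varphi\ra+3\sum_{i,a}\la\psi_{ia},\varphi\ra^2=\la P(u),\varphi\ra\le\Gamma\|D\varphi\|_p .
\end{equation}

\noindent\textbf{Case (1): $1<p\le2$.} By \eqref{holder} and \eqref{basic}, $\|D\varphi\|_p+|c|\lesssim\Gamma$. The result follows from Propositions \ref{inter}(1) and \ref{iterate}(2), as $\zeta_k$ is increasing.

\noindent\textbf{Case (2): $p>2$.} Now \eqref{basic} gives $\|D\varphi\|_p^{p-1}\lesssim\Gamma$ and $E(u,w)\lesssim\Gamma^q\le\Gamma$. We claim that again
\begin{equation}\label{cGamma}
|c|\lesssim\Gamma .
\end{equation}
Assume $c\ne0$, take $t$ as in Proposition \ref{inter}(1), and work in the $i$-th frame. Let $R=|c|^{-1/\alpha}$, and let $\chi_R$ be a standard cutoff function supported in $B_R$ and equal to $1$ on $B_{R/2}$. Let $Z$ be $Z_0$ or $\chi_RZ_1$; both satisfy \eqref{tame}. We apply Lemma \ref{vector}(2) to $(DU,Dw,Du)$ and to $(U,w,u)$, using the first entry of the minimum outside $F_i$ and the second on $F_i$. With \eqref{h1}, this gives
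\[
|\la P(u)-P(w),Z\ra-\B(\varphi,Z)|\lesssim\epsilon(E_i+I)+C(\epsilon)E(u,w),
\]
where, by \eqref{lip},
\[
I=\sum_j\int_{F_i\cap B_R}H_j^{p-1}H_i+U_j^{p^*-1}U .
\]

We show that $I\lesssim|c|$. If $\ell_j\to\infty$, then $R\lesssim Q_{ij}^{-1/\alpha}=o(\ell_j+|z_j|)$. So on $B_R$ we have $U_j\sim Q_{ij}\lesssim|c|\lesssim U$ and $H_j\lesssim H_i$. These terms, and the term $j=i$, are therefore $\lesssim\int_{F_i}|DU|^p+U^{p^*}\lesssim E_i$, by \eqref{h1}. If $j\ne i$ and $\ell_j\lesssim1$, then $1<\alpha+1<n$ yields
\[
\int U_j^{p^*-1}U=\int A(DU_j)\cdot DU\lesssim\int H_j^{p-1}H_i\lesssim\ell_j^{\frac{n-p}p}\int\frac{|x-z_j|^{1-n}}{(1+|x|)^{\alpha+1}}\,dx\lesssim Q_{ij}.
\]
Hence $E_i+I\lesssim|c|$ by Proposition \ref{inter}(1).

Since $\int U_j^{p^*-1}U\to0$ for $j\ne i$, we have
\[
\la P(w),Z_0\ra=-c_{i0}+o(|c|),\qquad \la P(w),\chi_RZ_1\ra=c_{i1}+o(|c|).
\]
Also $\B(\varphi,Z_0)=c_{i0}/3$. The function $\mathcal L(\chi_RZ_1)$ is supported in $B_R\setminus B_{R/2}$ and is $O(R^{-n})$, so
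\[
|\B(\varphi,\chi_RZ_1)|\lesssim R^{-\frac{n-p}p}\|\varphi\|_{p^*}=|c|^{1/q}\|\varphi\|_{p^*}\lesssim\epsilon|c|+C(\epsilon)E(u,w).
\]
As $|\la P(u),Z\ra|\lesssim\Gamma$, we arrive at $|c|\lesssim c_*\lesssim(\epsilon+o(1))|c|+C(\epsilon)\Gamma$. This proves \eqref{cGamma}, and with it $Q\lesssim\Gamma$.

The assumption on $k$ is equivalent to $\gamma_0+(k-1)\gamma>1/p^*$. Testing the equations of $\sigma_k$ and $w$ with $\sigma_k-w$ and using Proposition \ref{iterate}(1), we get
\[
\|D\sigma_k-Dw\|_p^{p-1}\lesssim\|\sigma_{k-1}^{p^*-1}-f\|_{(p^*)'}\lesssim\Gamma .
\]
The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
If $k\ge n^2$, then $n<p+kpq$ and $\gamma_0+(k-1)\gamma>1/p^*$. So \eqref{main-ineq} is contained in Theorem \ref{fine}.

Next take any sequence of families with $Q\to0$, and let $w$ be as in Proposition \ref{inter}(2). Since $P(\sigma_k)=\sigma_{k-1}^{p^*-1}-\sigma_k^{p^*-1}$, Proposition \ref{iterate} gives
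\begin{equation}\label{approx}
\Gamma(\sigma_k)\lesssim Q\quad(k\ge n^2),\qquad \int V^{p^*-1}|\sigma_j-\sigma_0|\lesssim Q\quad(j\ge0).
\end{equation}
If $Q$ is bounded away from zero, then $\Gamma(\sigma_k)\le CQ$ is trivial, since $\mathcal M_{\nu,k}$ is bounded in $\W$. This proves Theorem \ref{main}.

The upper bound in Corollary \ref{cor} now follows from \eqref{holder}. The lower bound follows from Theorems \ref{struwe} and \ref{main} when $\Gamma(u)$ is small, and it is trivial otherwise.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Fix distinct collinear points $x_1=0,x_2,\dots,x_\nu$ with mutual distances at least $1$. Let $U_i=U[Rx_i,1]$ with $R\to\infty$, so that $Q\sim R^{-\alpha}$. We begin with two observations.

First, $\|D\sigma_k-DV\|_p\to0$ for $k\ge1$ along any sequence of families with $Q\to0$. Indeed, $\|\sigma_0-V\|_{p^*}\to0$, $\Gamma(V)\to0$, and $(-\Delta_p)^{-1}\colon W^{-1,q}\to\W$ is uniformly continuous on bounded sets.

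Second, let $U_1',\dots,U'_\nu$ be any bubbles whose superposition $\sigma_k'$, or whose sum, is within a small fixed distance of $V$. As $\sigma_k'\lesssim\sum_jU_j'$, for each $i$ some $U_j'$ has integral $\gtrsim1$ over $B(Rx_i,1)$. So, after relabeling, $\ell_i'\sim1$ and $|z_i'-Rx_i|\lesssim1$. In particular the interaction of the primed family is comparable to $Q$, and \eqref{approx} applies to it.

\begin{proof}[Proof of (1)]
Fix a nonzero $\varphi\in C_c^\infty(\R^n\setminus\{0\})$ with $\varphi\ge0$, and a small $\epsilon>0$.

For $p\le2$ let $u=V+\epsilon\varphi$. Then $\Gamma(u)\lesssim\epsilon+o(1)$ as $R\to\infty$. By the two observations,
\[
\liminf\dist(u,\mathcal M_{\nu,k})\ge\inf_{z,\ell}\|D(U+\epsilon\varphi-U[z,\ell])\|_p\gtrsim\epsilon .
\]
The last inequality holds because, for $(z,\ell)$ near $(0,1)$, the norm of $D(U-U[z,\ell])$ on an annulus disjoint from the support of $\varphi$ controls its norm on $\R^n$.

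For $p>2$ we use, as in \cite{FZ}, a distant bump. Let $u=V+\epsilon\varphi(\cdot-Rx_0)$, with $x_0$ different from all $x_i$. Then $\Gamma(u)\lesssim\epsilon^{p-1}+o(1)$. The $L^p$ norms of $DV$ and $D\sigma'_k$ on the support of the bump tend to zero, so again $\liminf\dist(u,\mathcal M_{\nu,k})\gtrsim\epsilon$. In both cases, let $\epsilon\to0$ slowly.
\end{proof}

\begin{proof}[Proof of (2)]
Let $u=\sigma_{n^2+k}$, so that $\Gamma(u)\lesssim Q$. It suffices to show that $\|Du-D\sigma_k'\|_p\gtrsim\zeta_k(Q)$ for every primed family. As $\zeta_k(Q)\lesssim Q^{1/p}$, we may assume $\|Du-D\sigma_k'\|_p\le Q^{1/p}$. By \eqref{approx}, $\|U_1'-U\|_{L^1(B_1)}\lesssim Q^{1/p}$. So the parameters of these two bubbles differ by $O(Q^{1/p})$, and
\begin{equation}\label{param}
|U_1'-U|\lesssim Q^{1/p}U .
\end{equation}

\noindent\textbf{Step 1: $\sigma_{n^2}-U\gtrsim Q$ in $B_{R/2}$.} By comparison, $\sigma_j\ge\max_iU_i$ for all $j$. Hence $\phi=\sigma_{n^2}-U$ is a nonnegative supersolution of
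\[
-\dv(\mathbf aD\phi)=0,\qquad \mathbf a=\int_0^1A'(DU+sD\phi)\,ds .
\]
For a small fixed $\epsilon$ we have $\phi\ge U_2-U\ge Q$ on $B(Rx_2,2\epsilon R)$. On the connected set $B_{CR}\setminus\bigcup_iB(Rx_i,\epsilon R)$, (P3) gives $|D\sigma_{n^2}|\lesssim Q/R\sim|DU|$. So all eigenvalues of $\mathbf a$ are comparable to $(Q/R)^{p-2}$ there. The weak Harnack inequality gives $\phi\gtrsim Q$ on $\partial B_{R/2}$, and the comparison principle extends this to $B_{R/2}$.

In $B_{R/2}$ we have $\sigma_0'-U_1'\lesssim Q(Q/U)^{\min\{r,2\}-1}$. Since $r>1$, \eqref{param} shows that for suitable constants $C_1,c_1>0$,
\begin{equation}\label{phi0}
\sigma_{n^2}-\sigma_0'\gtrsim Q\quad\text{on }B_{2\rho}\setminus B_\rho,\qquad\text{if }C_1R^{1/q}\le\rho\le c_1R .
\end{equation}

\noindent\textbf{Step 2: transfer to the $k$-th iterate.} For $\rho$ in this range and $0\le j\le k$, put
\[
s_j(y)=\rho^\alpha\sigma_{n^2+j}(\rho y),\qquad s_j'(y)=\rho^\alpha\sigma_j'(\rho y).
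\]
For $j\ge1$ we have $-\Delta_ps_j=\rho^{-q}s_{j-1}^{p^*-1}$, and the same equation holds with primes. If $\rho\to\infty$ and $\rho/R\to0$, then by (P3) and (P4) the rescaling of any fixed iterate converges in $C^1_\loc(\R^n\setminus\{0\})$, along a subsequence, to a positive multiple of $|y|^{-\alpha}$. So, if $c_1$ is small, all the rescaled iterates involved have radial derivative at most $-1/C$ on $B_4\setminus B_{1/2}$. The rescalings of $\sigma_0$ and $\sigma'_0$ are uniformly smooth there. By Schauder estimates and induction, $s_j$ and $s_j'$ are bounded in every $C^m(B_2\setminus B_1)$.

Consequently $\phi_j=s_j-s_j'$ satisfies
\[
-\dv(\mathbf a_jD\phi_j)=\rho^{-q}b_j\phi_{j-1}\quad\text{in }B_2\setminus B_1,
\]
where $\mathbf a_j$ and $b_j$ are uniformly smooth and $b_j\sim1$. Multiply $\phi_0$ by a fixed nonnegative test function, use these $k$ equations, and integrate by parts. With \eqref{phi0} we obtain
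\[
\rho^\alpha Q\lesssim\rho^{kq}\|D\phi_k\|_{L^1(B_2\setminus B_1)} .
\]
By H\"older's inequality and scaling,
\[
\int_{B_{2\rho}\setminus B_\rho}|Du-D\sigma_k'|^p\gtrsim Q^p\rho^{n-p-kpq} .
\]
Summing over the dyadic $\rho$ in the range of \eqref{phi0} gives $\|Du-D\sigma_k'\|_p^p\gtrsim\zeta_k(Q)^p$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $u=\sigma_{n^2}$, so that $\Gamma(u)\lesssim Q$. Suppose that $\|Du-\sum_iDU_i'\|_p=o(Q^{1/p})$. Then $\ell_i'\to1$ and $z_i'-Rx_i\to0$. The rescaling $v\mapsto R^\alpha v(R\,\cdot)$ multiplies $\|Dv\|_p$ by $R^{\alpha/p}\sim Q^{-1/p}$. Hence, by (P3), $R^\alpha u(R\,\cdot)$ converges in $C^1_\loc$ away from the points $x_i$ to $a_{n,p}\Phi$, where $\Phi(y)=\sum_i|y-x_i|^{-\alpha}$. So $\Phi$ is $p$-harmonic away from the $x_i$. However, a direct computation (compare \cite{CZ}) gives, where $D\Phi\ne0$,
\[
\Delta_p\Phi=-(p-2)\alpha(\alpha+2)|D\Phi|^{p-2}\sum_i|y-x_i|^{-\alpha-2}\sin^2\vartheta_i .
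\]
Here $\vartheta_i$ is the angle between $y-x_i$ and $D\Phi(y)$. For $p\ne2$ this is nonzero outside the line through the $x_i$, a contradiction.
\end{proof}

In all three parts $\Gamma(u)>0$, because $u$ is positive and is not a bubble.

\appendix
\section{Proof of Lemma \ref{cap} for $p>2$}

Since $p>2$, we have $n\ge3$ and $q<2$, and it suffices to take $G=|Dw|/w$. Write
\[
g=|Dw|,\qquad F=\{\theta=1\},\qquad \mathcal C=\int g^{p-2}w^2|D\theta|^2+(g^p+w^{p^*})\theta^2 .
\]

\noindent\textbf{Step 1: the case $w=U$.} On $B_2$ we have $g^{p-2}\sim|x|^{2-q}$. The Caffarelli--Kohn--Nirenberg inequality $\|\phi\|_{2n/(n-q)}^2\lesssim\int|x|^{2-q}|D\phi|^2$ from \cite{CKN}, applied to a cutoff of $\theta$, gives $\mu(F\cap B_1)^{1-q/n}\lesssim\mathcal C$. On $A_\rho=B_{2\rho}\setminus B_\rho$ with $\rho\ge1$, Sobolev's inequality gives
\[
\mu(F\cap A_\rho)^{1-\frac qn}\lesssim\rho^{-\frac{n-q}{p-1}-n}\int_{A_\rho}\rho^2|D\theta|^2+\theta^2 .
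\]
As $\frac{n-q}{p-1}\ge\alpha$, the right side is bounded by the part of $\mathcal C$ on $A_\rho$. Summing over dyadic $\rho$ proves the lemma with $\gamma_0$.

\medskip
\noindent\textbf{Step 2: levels of $H$ at which $Dw$ does not degenerate.} Let now $w$ be any admissible sequence. For $1\le i,j\le\nu$ put
\[
d_{ij}=\ell_i+\ell_j+|z_i-z_j|,\qquad h_{ij}=\ell_i^{\alpha/p}d_{ij}^{-\alpha-1} .
\]
Call $h>0$ \emph{regular} if it lies in none of the intervals $[h_{ij}/L,Lh_{ij}]$. We claim that, for a large fixed $L$,
\begin{equation}\label{radial}
Dw(x)\cdot(z_i-x)\ge L^{-1}H(x)d_i(x)\qquad\text{whenever }H(x)=H_i(x)\text{ is regular.}
\end{equation}

Suppose that this fails at points $x$ along a subsequence with $L\to\infty$. Put $h=H(x)$ and $\rho=d_i(x)$. By regularity, each $d_{ij}/\rho$ tends to $0$ or to $\infty$, and $\ell_i/\rho\to0$. If $d_{ij}/\rho\to0$, then $H_j(x)\le h$ gives $\ell_j\lesssim\ell_i$. If $d_{ij}/\rho\to\infty$, then $H_j\sim h_{ji}$ on every ball $B(z_i,C\rho)$. Thus $h_{ji}\lesssim h$, and so $h_{ji}=o(h)$ by regularity.

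Consider $W(y)=(w(z_i+\rho y)-w(x))/(\rho h)$. By \eqref{lip}, $\limsup|DW|\lesssim|y|^{-\alpha-1}$ locally uniformly in $\R^n\setminus\{0\}$. Since $U_j^{p^*-1}\sim H_j^{p-1}d_j^{-1}(\ell_j/d_j)^q$, also $\Delta_pW\to0$ locally uniformly there. By (P3) and (P4), $W\to a|y|^{-\alpha}+b$ in $C^1_\loc(\R^n\setminus\{0\})$. The inward flux of $A(DW)$ through $\partial B_1$ equals $\ell_i^{-(n-p)/p}\int_{B(z_i,\rho)}f\gtrsim1$. So $a>0$, which contradicts the choice of $x$.

We fix $L$ such that \eqref{radial} holds and $\epsilon:=L^{-1/(\alpha+1)}<\frac1{8\nu}$.

\medskip
\noindent\textbf{Step 3: localization.} Choose levels $h_l$, $l\in\mathbb Z$, such that $4\le h_{l+1}/h_l\le C$ and all numbers in $[h_l,2h_l]$ are regular. Let $\eta_l$ be the continuous piecewise affine function that vanishes outside $[h_l,2h_{l+2}]$ and equals $1$ on $[2h_l,h_{l+2}]$. To each $l$ and each component $\Omega$ of $\{H>h_l\}$ we associate the cutoff function $\eta=\mathbf 1_\Omega\,\eta_l(H)$. The sets $\{\eta=1\}$ cover $\R^n$.

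Fix $l$ and $\Omega$, write $h=h_l$, and define $\rho_i$ by $\ell_i^{\alpha/p}\rho_i^{-\alpha-1}=h$. Then $\Omega$ is a union of nonempty balls $\{d_i<\rho_i\}$, $i\in\mathcal J$. Let $d=\rho_j$ be the largest $\rho_i$ with $i\in\mathcal J$. For $i\in\mathcal J$, connectedness gives $d_{ji}\le(2\nu+2)d$, and then regularity gives $d_{ji}<\epsilon d$. Hence
\[
\mathcal A:=\{d/4<|x-z_j|<d/2\}\subset\Omega\subset B(z_j,2d),
\]
and $H\sim h$ on $\mathcal A$. Let $\Omega'=\Omega\cap\{H\le Ch\}$, with $C$ so large that $\Omega'$ contains $\mathcal A$ and $\{\eta>0\}$.

The set where $D\eta\ne0$ has an \emph{outer} part, where $H<2h$, and an \emph{inner} part, where $H>h_{l+2}$. On both parts $g\sim h$, by \eqref{lip} and \eqref{radial}. At almost every point of these parts there is $i\in\mathcal J$ with $H=H_i$, $DH=DH_i$, $x\in B(z_i,\rho_i)$ and $|D\eta|\lesssim1/\rho_i$. On the outer part $d_j>d/2$, and so $d_i\gtrsim d$. On the inner part \eqref{radial} gives a sign. Thus
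\begin{equation}\label{collar}
|D\eta|\lesssim1/d\ \text{ on the outer part},\qquad A(Dw)\cdot D\eta\le0\ \text{ on the inner part.}
\end{equation}

Since $\alpha+1<n$, the maximal function of $H$ is $\lesssim H$. So for a ball $B$ of radius $\rho$ and $x\in B$, the mean value $w_B$ satisfies
\[
|w(x)-w_B|\lesssim\int_BH(y)|x-y|^{1-n}dy\lesssim\rho H(x).
\]
Therefore the oscillation of $w$ on $Y=\Omega'\cap B$ is at most $\omega=C\rho h$. As $w\gtrsim U_j\gtrsim hd$ on $\Omega$, it follows that $w\sim b$ on $\Omega'$ for some number $b\gtrsim hd$. Testing $-\Delta_pw=f$ with $\min\{(w-\inf_Yw)_+,\omega\}\theta^2$, whose first factor is $\lesssim\omega w/b$, we get
\begin{equation}\label{level}
\int_Yg^p\theta^2\lesssim\frac{\rho h}b\,\mathcal C .
\end{equation}

Set
\[
M=bh^{p-1}d^{n-1},\qquad \cc=\frac{\mathcal C}M,\qquad \delta=\frac{d\,b^{p^*-1}}{h^{p-1}},\qquad \lambda=d\,b^{\frac p{n-p}} .
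\]
Then $M\delta=\lambda^n\sim\mu(\mathcal A)\lesssim1$. Since $H\gtrsim V^{n/(n-p)}$, we also have $\delta\lesssim\lambda$. In the next step we replace $w$ by $w(z_j+d\,\cdot)/(hd)$, rescale $\theta$, $\eta$ and the $\rho_i$ accordingly, and keep the same letters. Then $g\lesssim1$ and $f=-\Delta_pw\sim\delta$ on $\Omega'$, and
\[
\int_{\Omega'}g^{p-2}|D\theta|^2+\delta\theta^2\lesssim\cc .
\]
Moreover, by \eqref{level},
\begin{equation}\label{cost}
\int g^{p-2}\theta^2|D\eta|^2\lesssim\sum_{i\in\mathcal J}\rho_i^{-2}\min\{\rho_i^n,\rho_i\cc\}\lesssim\cc^{\frac{n-2}{n-1}} .
\end{equation}

\medskip
\noindent\textbf{Step 4: the local estimate.} We show that
\begin{equation}\label{local}
\delta\,|F\cap\{\eta=1\}|\lesssim\cc^{\chi_0},\qquad \chi_0=\frac{2n-1}{2n-2} .
\end{equation}
We may assume $0<\cc\le1$. Put $\vartheta=\eta\theta$, $X=A(Dw)$ and $y=|X|$. As $f\in C^1$, we have $w\in C^2$ on $\{y>0\}$. There we use, in the weak sense, the identity
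\begin{equation}\label{bochner}
\dv(DX\,X-X\dv X)=\tr(DX)^2-(\dv X)^2,
\end{equation}
which is familiar from \cite{SZ}. Here $\tr(DX)^2$ is the trace of the square.

At a given point choose coordinates with $Dw$ in the direction of the first axis, and let $\mathsf S=g^{p-2}D^2w$. Then $DX={\rm diag}(p-1,1,\dots,1)\,\mathsf S$. With
\[
a=(p-1)\mathsf S_{11},\qquad \Theta=a^2+(p-1)\sum_{i\ge2}\mathsf S_{1i}^2,
\]
we have $Dy\cdot DX\,X=y\Theta$, $\ \Theta\sim|Dy|^2$ and $|DX\,X|\lesssim y|Dy|$. Since $\dv X=-f$,
\[
\tr(DX)^2\ge a^2+2(p-1)\sum_{i\ge2}\mathsf S_{1i}^2+\frac{(a+f)^2}{n-1}\ge\frac n{n-1}\Theta-Cf|Dy| .
\]

Let $\kappa=2-q\frac{n-2}n$. The condition $2<p<n$ gives $0<\kappa<\frac n{n-1}<q$. For $s>0$ let $\beta(y)$ be equal to $0$ for $y\le s/2$, to $y^{-\kappa}$ for $y\ge s$, and affine in between. Then
\[
\tfrac n{n-1}\beta+y\beta'\sim\beta+y|\beta'|\sim y^{-\kappa}\qquad\text{for }y>s/2 .
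\]
Testing \eqref{bochner} with $\beta(y)\vartheta^2$ and using Young's inequality, we find
\[
\int_{\{y>s/2\}}y^{-\kappa}|Dy|^2\vartheta^2\lesssim\int y^{2-\kappa}|D\vartheta|^2+s^{-\kappa}\int f^2\vartheta^2 .
\]
Now apply the $L^2$ Sobolev inequality to $(y^{1-\kappa/2}-(s/2)^{1-\kappa/2})_+\vartheta$. We have $y^{(2-\kappa)n/(n-2)}=g^p$, and $y^{2-\kappa}\lesssim g^{p-2}$ on $\Omega'$. Splitting according to whether $y\le s$ or $y>s$, and using \eqref{cost}, we obtain
\[
I:=\int_{\{\vartheta>1/2\}}g^p\lesssim\frac{s^q\cc}\delta+\Big(\cc^{\frac{n-2}{n-1}}+s^{-\kappa}\delta\cc\Big)^{\frac n{n-2}} .
\]
Choose $s^q=\delta\cc^{1/(n-1)}$. Since $\kappa<q$ and $\delta\lesssim1$, this gives $I\lesssim\cc^{n/(n-1)}$. Finally, test $-\Delta_pw=f$ with $(2\vartheta-1)_+$. By \eqref{collar},
\[
\delta\,|\{\vartheta=1\}|\lesssim\int_{\{\vartheta>1/2\}}X\cdot(\eta D\theta+\theta D\eta)\lesssim\cc^{1/2}I^{1/2}+I\lesssim\cc^{\chi_0},
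\]
which is \eqref{local}.

\medskip
\noindent\textbf{Step 5: summation.} We return to the original variables. Let $\chi=\frac1{1-\gamma}$, so that $1<\chi<\chi_0$. By \eqref{local}, and because $\delta\lesssim\lambda$ and $M=\lambda^n/\delta\gtrsim\lambda^{n-1}$,
\[
\mu(F\cap\{\eta=1\})\lesssim M\min\{\delta,\cc^{\chi_0}\}\le M^{1-\chi}\delta^{1-\chi/\chi_0}\mathcal C^\chi\lesssim\lambda^{\epsilon_1}\mathcal C^\chi,
\]
where
\[
\epsilon_1=1-\frac\chi{\chi_0}-(n-1)(\chi-1)=\chi\Big(\frac1{2n-1}-\frac1{2n}\Big)>0 .
\]
A pair $(l,\Omega)$ is determined by $l$ and $j$. For fixed $j$, the radii $d$ decrease at least geometrically in $l$, and
\[
\lambda^n\sim\mu(\mathcal A)\lesssim\sum_i\min\Big\{\Big(\frac d{d_i(z_j)}\Big)^n,\Big(\frac{d_i(z_j)}d\Big)^{\frac n{p-1}}\Big\} .
\]
Hence the sum of $\lambda^{\epsilon_1}$ over all pairs $(l,\Omega)$ is bounded, and $\mu(F)\lesssim\mathcal C^\chi$. \qed

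\end{document}
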